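\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OO}{\mathcal O}\newcommand{\GG}{\mathcal G}\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}\newcommand{\LL}{\mathcal L}\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}\newcommand{\YY}{\mathcal Y}\newcommand{\KK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}\newcommand{\DD}{\mathbb D}\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\DeclareMathOperator{\Sw}{Sw}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Gal}{Gal}

\title{On the Newton polygon of the ramification of \'etale cohomology groups}
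\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,U)$ be a projective strictly semi-stable pair over a complete discrete valuation ring with perfect residue field of positive characteristic, and let $\GG$ be a smooth $\ell$-adic sheaf on $U$, tame on the generic fiber. Leal's conjecture compares the largest ramification slope of the cohomology of $\GG$ with the largest slope of $\GG$ along the special fiber.

We prove that the whole Newton polygon of slopes of each cohomology group is bounded by the Newton polygons of $\GG$, up to a factor depending only on $(X,U)$. The rank, the dimension and the characteristic are arbitrary. For curves, and for the Euler characteristic of toric pairs of any dimension, we obtain a sharp inequality.
\end{abstract}

\section{Introduction}

Let $K$ be a complete discrete valuation field, of equal or mixed characteristic, whose residue field $k$ is perfect of characteristic $p>0$. Consider a proper strictly semi-stable pair $(X,U)$ over $\OO_K$ of relative dimension $d$, a prime $\ell\ne p$, and a smooth $\overline{\mathbb Q}_\ell$-sheaf $\GG$ of constant rank on $U$ that is tamely ramified along $X_K-U$. Let $D_i$ run over the irreducible components of the special fiber. We write $M_i$ for the complete local field at the generic point of $D_i$, and $\GG_i$ for the representation of $G_{M_i}$ given by $\GG$. Let $D_i^\circ$ be the complement in $D_i$ of the other components of $X-U$, and $\chi(D_i^\circ)$ its geometric Euler characteristic.

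Leal \cite{Le} conjectured that, if the Abbes--Saito group $G^{t+}_{M_i,\log}$ acts trivially on $\GG_i$ for all $i$, then $G^{t+}_{K,\log}$ acts trivially on every $H^j_c(U_{\overline K},\GG)$. She proved this for $d=1$, $\GG$ of rank one and $K$ of characteristic $p$, using the conductor formula of \cite{KS}. When the base is the henselization of a smooth curve over $k$, the conjecture was proved in every rank and dimension by Hu and Teyssier \cite{HT} for smooth $X$, and by Hu \cite{Hu} in general.

These results concern only the largest slope. They do not distinguish a sheaf of large rank with one large slope from a sheaf all of whose slopes are large. To take every slope into account, we attach to a representation $V$ with logarithmic slopes $\lambda_1\ge\dots\ge\lambda_n$ the \emph{truncated Swan conductors}
\[
\Sw^t V=\sum_{j}\max(\lambda_j-t,0),\qquad t\in\mathbb R_{\ge0}.
\]
For a complex we take the alternating sum. Thus $\Sw^0$ is the Swan conductor, and $\Sw^tV=0$ if and only if $G^{t+}_{\log}$ acts trivially. We have $\lambda_1+\dots+\lambda_m=\min_t(mt+\Sw^tV)$. So an inequality for all the $\Sw^t$ is the same as an inequality of Newton polygons.

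Our first result is in the setting of Leal's theorem, with no restriction on the rank or the characteristic.

\begin{theorem}\label{thm:curve}
If $d=1$, then for every $t\ge 0$
\[
-\Sw^tR\Gamma_c(U_{\overline K},\GG)\ \le\ -\sum_i\chi(D_i^\circ)\,\Sw^t\GG_i .
\]
\end{theorem}

Suppose for instance that $H^0_c=H^2_c=0$ and that all $\chi(D_i^\circ)\le0$. Form the list of the slopes of all the $\GG_i$, repeating those of $\GG_i$ exactly $|\chi(D_i^\circ)|$ times. This list has $\dim H^1_c$ entries. The theorem says that, for each $m$, the sum of the $m$ largest slopes of $H^1_c$ is at most the sum of the $m$ largest entries.

\begin{theorem}\label{thm:all}
Assume that $X$ is projective, of any relative dimension. There is a constant $B$, depending only on $(X,U)$, such that for all $\ell$, $\GG$, $j$ and $t\ge0$
\[
\Sw^tH^j_c(U_{\overline K},\GG)\ \le\ B\,\max_i\,\Sw^t\GG_i .
\]
\end{theorem}

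When the right side vanishes, this is Leal's conjecture for projective pairs. For $t=0$ it bounds the Swan conductor of each cohomology group by those of $\GG$, with a constant independent of the rank.

Both theorems are deduced from the next one. We call $(X,U)$ \emph{toric} if $X$ is a closed subscheme of a smooth projective split toric $\OO_K$-scheme $\TT$, the divisor $X-U$ is the pullback of the toric boundary, and each toric divisor pulls back to a disjoint union, possibly empty, of components of $X-U$. Every projective pair becomes toric when general hypersurfaces are added to its boundary.

\begin{theorem}\label{thm:toric}
If $(X,U)$ is toric, then for every $t\ge0$
\[
0\ \le\ (-1)^d\Sw^tR\Gamma_c(U_{\overline K},\GG)\ \le\ (-1)^d\sum_i\chi(D_i^\circ)\,\Sw^t\GG_i .
\]
\end{theorem}

The upper bounds in Theorems \ref{thm:curve} and \ref{thm:toric} are sharp. Since $\chi(U_{\overline K})=\sum_i\chi(D_i^\circ)$, they are equalities for all $t$ whenever $\GG$ comes from a representation of $G_K$. We do not treat proper pairs that are not projective; these occur only for $d\ge2$. We also leave open whether the inequalities hold slope by slope, rather than for partial sums.

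The method is to twist $\GG$ successively by sheaves of slowly increasing slope, and to control each step by semi-continuity and stationary phase. This kind of deformation goes back to Laumon \cite{La2}. Detecting slopes by twisting with characters of $G_K$ is Leal's device. The congruences of Section 3 are inspired by the work of Deligne \cite{De} and Hattori \cite{Ha} on close local fields.

In Section 2 we fix conventions. In Section 3 we give a criterion for a ramification group to act trivially on the cohomology of an affinoid. In Section 4 we prove a form of the Deligne--Laumon semi-continuity theorem that is valid in mixed characteristic. Section 5 treats stationary phase, and Section 6 contains the proofs of the three theorems.

\section{Preliminary notions}

\subsection{The Abbes--Saito filtration}

Fix a uniformizer $\pi$ of the initial field. On every valued extension we normalize the valuation by $v(\pi)=1$, and we measure ramification with respect to $v$. Thus, if $v(M^\times)=\epsilon_M\Z$, our groups $G_M^r$ and $G^r_{M,\log}$ are those of index $r/\epsilon_M$ in \cite{AS1}. They satisfy
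\begin{equation}\label{eq:nonlog}
G_M^{r+\epsilon_M}\subset G^r_{M,\log}\subset G_M^r .
\end{equation}
The logarithmic filtration is the classical upper filtration when the residue field is perfect. Slopes are always logarithmic. A disc or polydisc of radius $|\pi|^s$ is said to have \emph{depth} $s$.

\begin{definition}
Let $B$ be a flat algebra, topologically of finite type, over the valuation ring of a complete extension of $K$. Let $B[Y_1,\dots,Y_m]/(f_1,\dots,f_l)$ be a finite $B$-algebra, \'etale after inverting $\pi$. Let $r>0$ be rational. The finite \'etale cover $\{f_1=\dots=f_l=0\}$ of $\Spa B[1/\pi]$ is \emph{$r$-split} if it is a retract, over $\Spa B[1/\pi]$, of its \emph{tube} $\{v(Y_\nu)\ge0,\ v(f_\nu)\ge r\text{ for all }\nu\}$.
\end{definition}

Every such cover is $r$-split for large $r$. Indeed, by \'etaleness its identity map extends to a neighborhood, and the tubes are cofinal among neighborhoods.

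By definition \cite[\S3.1]{AS1}, $G_M^r$ acts trivially on a finite Galois extension $L/M$ if and only if each geometric connected component of the tube of a presentation of $\OO_L$ contains exactly one geometric point of $\Spec L$. In that case $L/M$ is $r$-split.

\begin{lemma}\label{lem:ext}
Let $M'/M$ be an extension of complete discrete valuation fields.
\begin{enumerate}
\item Restriction from $G_M$ to $G_{M'}$ does not increase slopes.
\item It preserves slopes if the ramification index is prime to $p$ and the residue extension is separable.
\item Given $M$ and $\epsilon>0$, there is an $M'$ with algebraically closed residue field and ramification index prime to $p$ for which no slope decreases by more than $\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) is \cite[Lemma 5.2]{AS2}. It allows us to make $\epsilon_M$ arbitrarily small. By \eqref{eq:nonlog}, it is then enough to prove (1) and (3) for the non-logarithmic filtration. There (1) follows from the definition, because a tube for $L\otimes_MM'$ maps to the base change of a tube for $L$. Part (3) follows from Saito's theorem \cite{Sa}: there is a ``tangentially dominant'' extension $M'$, with ramification index one and perfect residue field, such that $G^r_{M'}$ maps onto $G^r_M$ for all $r>\epsilon_M$.
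\end{proof}

An extension of $K$ is \emph{admissible} if it is complete and discretely valued, its residue field is algebraically closed, and its ramification index is prime to $p$. By (2), such an extension changes neither the slopes of the cohomology nor those of the $\GG_i$. We therefore assume from now on that $k$ is algebraically closed, and we make admissible extensions freely. We denote by $C$ the completed algebraic closure of $K$. The cohomology of a variety or an analytic space over $K$ always means its geometric cohomology.

\subsection{Truncated Swan conductors}

Let $\Lambda$ be a finite field of characteristic $\ell$, enlarged when necessary. A \emph{local system} is a locally constant constructible sheaf of $\Lambda$-modules.

The wild inertia group is a pro-$p$ group. Hence $\Sw^t$ is additive in exact sequences, and the numbers $\Sw^t\GG_i$ and $\Sw^tR\Gamma_c(U,\GG)$ do not change when $\GG$ is replaced by the reduction of a lattice. If $V\to U$ is a torsor under an $\ell$-group of order $q$, the direct image of $\Lambda$ is unipotent, so
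\begin{equation}\label{eq:cover}
\Sw^tR\Gamma_c(V,\GG)=q\,\Sw^tR\Gamma_c(U,\GG).
\end{equation}
The tensor product of two isoclinic representations of different slopes is isoclinic of the larger slope. In particular,
\begin{equation}\label{eq:tensor}
\Sw^t(V\otimes W)=\dim W\cdot\Sw^tV\quad\text{if all slopes of $W$ are at most $t$.}
\end{equation}

\subsection{Semi-stable pairs}

We need a class of pairs that is stable under ramified base change. Let $\pi_0$ be a nonzero element of the maximal ideal of $\OO_K$. A \emph{chart} is an \'etale algebra $A$ over
\[
\OO_K[T_0,\dots,T_d]/(T_0\cdots T_h-\pi_0).
\]
A \emph{pair} is a proper $\OO_K$-scheme $X$ with a finite family of Cartier divisors, with complement $U$, such that the special fiber is covered by charts of the following kind: the divisors meeting the chart are defined by $T_0,\dots,T_m$ for some $m\ge h$, and the other $T_\nu$ are units. Strictly semi-stable pairs are those for which $\pi_0$ is a uniformizer. In all cases the $D_i$ are the reduced components of the special fiber; they are smooth.

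We call a finite family of hypersurfaces \emph{generic} if the reductions of their coefficients are algebraically independent over the residue field of a field $K_0$ over which $X$, $U$ and $\GG$ are defined. By Bertini's theorem, adding generic hypersurfaces to the boundary gives a pair, and so does intersecting with them. In the second case, the generic points of the new special fiber lie over the generic points of the original one. So the slopes of $\GG$ there are bounded by those of the $\GG_i$, by Lemma \ref{lem:ext}(1).

\begin{lemma}\label{lem:toric}
A projective pair becomes toric after adding to its boundary finitely many generic hyperplane sections, for suitable projective embeddings.
\end{lemma}
\begin{proof}
Each boundary divisor is a difference of very ample divisors. So we can embed $X$ in a product $\PP$ of projective spaces in such a way that the line bundle of each boundary divisor extends to a line bundle $\MM_\nu$ on $\PP$. Choose generic coordinates on each factor. The equations of the boundary divisors lift $X$ to the total space of $\bigoplus\MM_\nu$. Take for $\TT$ the fiber product over $\PP$ of the projective completions of the $\MM_\nu$.
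\end{proof}

\section{The action of the ramification groups}

Let $A$ be a chart and $r>0$ a rational number. A \emph{monomial} is the product of an element of $K^\times$, a unit of $A$, and integral powers of the $T_\nu$. An \emph{$r$-domain} is an affinoid subdomain $\Omega$ of $\Spa\widehat A[1/\pi]$ on which no $T_\nu$ vanishes, and which is defined by finitely many inequalities $v(g)\ge s$, where either $g$ is a monomial, or $g\in A$ and $s\le r$.

We use the diamond $\Omega^\diamond$ of \cite{Sc}, which has the same \'etale site as $\Omega$. Let $S=\Spa(R,R^+)$ be a strictly totally disconnected perfectoid space of characteristic $p$; such spaces form a basis of the v-topology. A point $x\in\Omega^\diamond(S)$ consists of an untilt $\theta:W(R^+)\to O$ and a homomorphism $x:A\to O$ satisfying the inequalities. Since \'etale covers of $S$ split, the ideal $\pi^rO$ makes sense, and $a\mapsto\theta[a]$ maps $R^\times$ onto $O[1/\pi]^\times$.

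Let $x'$ be a second point, with untilt $\theta':W(R^+)\to O'$, and suppose that $\theta^{-1}(\pi^rO)=\theta'^{-1}(\pi^rO')$. Then $\theta$ and $\theta'$ induce isomorphisms
\[
O/\pi^r\cong O'/\pi^r,\qquad O[1/\pi]^\times/(1+\pi^rO)\cong O'[1/\pi]^\times/(1+\pi^rO').
\]
We write $\alpha\equiv\alpha'$, respectively $\alpha\approx\alpha'$, for elements that correspond under them. If $\alpha\approx\alpha'$ and $\alpha\in O$, then $\alpha'\in O'$ and $\alpha\equiv\alpha'$.

We call $x$ and $x'$ \emph{congruent} if, in addition, $x(g)\equiv x'(g)$ for all $g\in A$ and $x(g)\approx x'(g)$ for all monomials $g$. These conditions are divisibilities, which can be tested at the points of $S$. They therefore define a subsheaf $Z\subset\Omega^\diamond\times\Omega^\diamond$, with projections $p_1$ and $p_2$.

\begin{definition}
A finite \'etale cover $V$ of $\Omega$ is \emph{$r$-stable} if there is a morphism $p_1^*V\to p_2^*V$ over $Z$ that is the identity on the diagonal. A local system is \emph{$r$-stable} if it becomes constant on an open and closed part, surjecting onto $\Omega$, of an $r$-stable cover.
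\end{definition}

We use the same definition on the whole locus $\{T_0\cdots T_d\neq0\}$ of a chart. Stability is preserved by increasing $r$, by fiber products of covers, and by tensor products of local systems. It is also preserved by extension of $K$, and by pullback along homomorphisms of charts that send the $T_\nu$ to monomials.

\begin{lemma}\label{lem:stable}
\begin{enumerate}
\item Let $\beta:B\to\OO^+(\Omega)$ be a homomorphism such that $x(\beta(b))\equiv x'(\beta(b))$ for all $b\in B$ and all congruent $x,x'$. Then the pullback of an $r$-split cover of $\Spa B[1/\pi]$ is $r$-stable.
\item Let $(X,U)$ be a pair and $\GG$ a local system on $U$, tame on the generic fiber. For some $r_0$, the sheaf $\GG$ is $r_0$-stable on each member of a finite covering by charts.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Y$ be a point of the cover above $x$, and choose $Y'\equiv Y$ with coordinates in $O'$. Then $Y'$ lies in the tube above $x'$, and we apply the retraction. The possible $Y'$ form a polydisc, so the result does not depend on the choice.

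(2) Let $V$ be the cover defined by the monodromy of $\GG$. By Abhyankar's lemma there is an integer $q$, invertible in $K$, with the following property. If $A_q$ is obtained from the chart $A$ by adjoining $q$-th roots of the horizontal boundary coordinates, then the normalization of $A_q$ in the pullback of $V$ is \'etale after inverting $\pi$. It is $r_1$-split for some $r_1$.

Let $x,x'$ be congruent at level $r$, and let $\theta[a]$ be a $q$-th root of $x(T_\nu)$. Then $x'(T_\nu)=\theta'[a]^qu$ with $u\in1+\pi^rO'$. For large $r$, the binomial series defines a $q$-th root $\theta'[a]u^{1/q}$ of $x'(T_\nu)$, which depends only on $\theta[a]$. Hence a lift of $x$ to $A_q$ determines a lift of $x'$, and the two lifts agree modulo $\pi^{r-v(q)}$. If $r-v(q)\ge r_1$, we continue as in (1). This shows that $V\times_AA_q$ is $r$-stable.
\end{proof}

Here is our criterion.

\begin{proposition}\label{prop:criterion}
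If $\MM$ is an $r$-stable local system on an $r$-domain $\Omega$, then $G^r_{K,\log}$ acts trivially on every $H^j(\Omega,\MM)$.
\end{proposition}
\begin{proof}
By the \v Cech spectral sequence, and because $G^r_{K,\log}$ is a pro-$p$ group, it suffices to treat $H=H^j(V,\Lambda)$ for an $r$-stable cover $V$. This group is finite \cite[6.1.1]{Hub}. Let $L/K$ be a finite Galois extension through which the action factors, and let $\sigma\in\Gal(L/K)^r$. Rescaling $v$, we may assume that $\pi$ is a uniformizer of $K$.

We first join $1$ to $\sigma$ by a disc. Let $\pi_L$ be a uniformizer of $L$, let $f\in\OO_K[Y]$ be its minimal polynomial, and put $s=\psi_{L/K}(r)/[L:K]$. Then $v(\sigma\pi_L/\pi_L-1)\ge s$. By \cite[IV, \S3, Lemma 3]{Se},
\begin{equation}\label{eq:herbrand}
v(u-1)\ge s\quad\Longrightarrow\quad v(f(\pi_Lu))=\sum_{\tau\in\Gal(L/K)} v(\pi_Lu-\tau\pi_L)\ge r+1 .
\end{equation}
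Choose $\varpi\in C^\flat$ with $\varpi^\sharp=\pi_L$. Put $\rho=\max_{m\ge0}p^m(s-mv(p))$ in characteristic $0$, and $\rho=s$ in characteristic $p$. Let $T$ be the perfectoid disc $\{v(w-1)\ge\rho\}$ over $C^\flat$. A point $w\in T(S)$ gives two untilts over $L$:
\[
O=W_{\OO_L}(R^+)/(\pi_L-[\varpi]),\qquad O'=W_{\OO_L}(R^+)/(\pi_L-[\varpi w]).
\]
Here $W_{\OO_L}$ denotes ramified Witt vectors \cite{FF}, or power series in characteristic $p$. We obtain two maps $T\to\Spd L$, and hence two maps $a,a':T\to\Spd K$.

The $p$-th power map sends the disc $v(u-1)\ge s'$ onto the disc $v(u-1)\ge\min(ps',s'+v(p))$. Iterating this fact gives two consequences. First, $[w]$ is congruent to $1$ modulo $\pi^s$ in both $O$ and $O'$. Second, there is a point $w_1\in T(C^\flat)$ with $w_1^\sharp=\sigma\pi_L/\pi_L$. At $w=1$ the two points of $\Spd L$ coincide, and at $w=w_1$ they differ by $\sigma$. In both cases $a=a'$.

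The kernels of the maps from $W_{\OO_K}(R^+)$ to $O$ and $O'$ are generated by $f([\varpi])$ and $f([\varpi w])$. By \eqref{eq:herbrand}, these two maps induce an $\OO_K$-linear isomorphism $O/\pi^{r+1}\cong O'/\pi^{r+1}$. Hence $\equiv$ and $\approx$ are defined, and $\alpha\approx\alpha$ for all $\alpha\in K^\times$.

Let $Z_T$ be the sheaf of triples $(w,x,x')$ with $x$ above $a(w)$, $x'$ above $a'(w)$, and $x,x'$ congruent. Fix $(w,x)$. To give $x'$ is to choose $x'(T_\nu)\approx x(T_\nu)$ for $1\le\nu\le d$. Indeed, the equation of the chart then determines $x'(T_0)$, the extension to $A$ exists and is unique by \'etaleness, and $x'$ satisfies the inequalities of $\Omega$ automatically. The same holds with $x$ and $x'$ exchanged. So both projections
\[
a^*\Omega^\diamond\longleftarrow Z_T\longrightarrow a'^*\Omega^\diamond
\]
are, v-locally on the target, relative closed polydiscs.

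Polydiscs are acyclic, and cohomology commutes with base change for quasi-compact quasi-separated maps \cite[Proposition 17.6]{Sc}. Therefore the morphism $p_1^*V\to p_2^*V$ induces a map $a'^*H\to a^*H$ of sheaves on $T$. Restricting to the diagonal shows that this map is the identity at $w=1$ and at $w=w_1$. Trivialize both sheaves by the maps to $\Spd L$. We get a locally constant function $T\to\mathrm{End}(H)$, equal to $1$ at $w=1$ and to $\sigma^{\pm1}$ at $w=w_1$. Since $T$ is connected, $\sigma$ acts trivially.
\end{proof}

\section{The Deligne--Laumon inequality}

\begin{theorem}\label{thm:DL}
Let $\HH$ be a constructible sheaf of $\Lambda$-modules on $\mathbb A^1_K$. Assume that it is locally constant near every closed point with $0<|z|\le1$, tame at $0$, and geometrically without nonzero sections supported at $0$. Let $\zeta$ be an element of the residue field of an admissible extension, transcendental over $k$, and let $[\zeta]$ be its Teichm\"uller lift. Then $\Sw^t\HH_0\le\Sw^t\HH_{[\zeta]}$ for all $t\ge0$.
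\end{theorem}

We prove this by writing the difference of the Swan conductors as an Euler characteristic. Let $F$ be the completed algebraic closure of $k((z))$, and put
\[
\YY_K=\Spa F\times_{k}\Spd K .
\]
The untilt $z^\sharp$ maps $\YY_K$ to the closed unit disc over $K$. In the next lemma and its proof, Swan conductors and slopes over each field have their usual normalization.

\begin{lemma}\label{lem:GOS}
Let $\HH$ be a local system on $\Spec K\langle z\rangle$, and put $h^j=\dim H^j(\YY_K,\HH)$. Then $h^0\le\rk\HH$, $h^1$ is finite, $h^j=0$ for $j\ge2$, and
\[
h^0-h^1=\Sw\HH_0-\Sw\HH_{[z]}.
\]
Here $[z]$ lies in the admissible extension with ramification index one and residue field $\overline{k(z)}$.
\end{lemma}
\begin{proof}
Suppose first that $K=k((u))$. Then $\YY_K$ is the diamond of the punctured open unit disc over $F$. By \cite[5.4.53]{GR}, $\HH$ comes from the complement of the line $u=0$ in an \'etale neighborhood of that line in the $(z,u)$-plane. Let $\iota$ be the inclusion of this complement. By \cite[Corollary 3.5]{Be2}, $R\Gamma(\YY_K,\HH)$ is the stalk at the origin of the nearby cycles of $R\iota_*\HH$ for the function $z$. It lies in degrees $0$ and $1$, and it has the same Euler characteristic as for $\iota_!\HH$. The formula is then the theorem of Deligne and Laumon \cite[Th\'eor\`eme 5.1.1]{La1}. Note also that $H^0$ embeds in the Galois invariants of $\HH_{[z]}$.

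Now let $K$ have characteristic $0$ and absolute ramification index $e$. Choose a positive integer $m\in\{e-1,e\}$ prime to $p$, so that $e/2\le m\le e$. The graded piece of $H^1(K,\Z/p)$ of conductor $m$ is isomorphic to $k$. Hence there is an extension $L/K$ with group $(\Z/p)^2$ and the single break $m$. Since $G_K$ has cohomological dimension one, $L$ is contained in a $\Z_p^2$-extension. The group $G^m_{K,\log}$ surjects onto the Frattini quotient of $\Z_p^2$, and hence onto $\Z_p^2$. Let $K_1$ and $K_2$ be the completions of the two $\Z_p$-extensions given by the coordinates.

By \cite{Wi}, the tilt of $K_i$ is the completed perfection of a field of norms $k((u))$. Its upper filtration is induced by that of $G_K$, after reindexing by a Herbrand function which is the identity on $[0,m]$. The tilt of $K_i\langle z^{1/p^\infty}\rangle$ is the completed perfection of $k((u))\langle z\rangle$. So the first paragraph applies to $\YY_{K_i}$, with Swan conductors taken in the fields of norms.

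Let $K'$ be a finite layer of $K_i/K$, and $\gamma$ a topological generator of the group of $K_i/K'$. The direct image of $\Lambda$ under $\YY_{K_i}\to\YY_{K'}$ is the sum of $\Lambda$ and a sheaf on which $\gamma-1$ is invertible. Hence
\begin{equation}\label{eq:inv}
H^j(\YY_{K'},\HH)=H^j(\YY_{K_i},\HH)^{\gamma}.
\end{equation}
This proves all the assertions except the formula.

Let $\Delta(K)$ be the difference between the two sides of the formula, and let $s$ be the largest slope of $\HH_0$ and $\HH_{[z]}$. We prove that $\Delta(K)=0$ by induction on $\lfloor4s/e\rfloor$.

Suppose that $s<m$. We have $G_{K_i}G^m_{K,\log}=G_K$, so the slopes of $\HH_0$ and $\HH_{[z]}$ do not change over $K_i$. A nontrivial finite character $\xi$ of the group of $K_1/K$ has slope at least $m$ over $K_2$. Thus, over $K_2$, both fibers of $\HH\otimes\xi$ are isoclinic of the same positive slope. The first paragraph gives $H^*(\YY_{K_2},\HH\otimes\xi)=0$, and \eqref{eq:inv} gives $H^*(\YY_K,\HH\otimes\xi)=0$. Consequently $H^*(\YY_K,\HH)=H^*(\YY_{K'},\HH)$ for every finite layer $K'$ of $K_1$. For large $K'$ this is the whole of the finite group $H^*(\YY_{K_1},\HH)$, by \eqref{eq:inv}. The formula for $K_1$ now gives $\Delta(K)=0$.

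Suppose that $s\ge m$. Let $L_0,\dots,L_p$ be the subfields of $L$ of degree $p$ over $K$. We have $\sum_\nu\mathrm{Ind}_{L_\nu}^K1=p\cdot1+\mathrm{Ind}_L^K1$. The discriminant terms in the induction formula for Swan conductors are the same at $0$ and at $[z]$, so
\[
p\,\Delta(K)=\sum_\nu\Delta(L_\nu)-\Delta(L).
\]
Over one of these fields, of degree $q\ge p$, the slopes are at most $m+q(s-m)$ and the absolute ramification index is $qe$. The ratio $s/e$ has therefore dropped by at least $(1-1/q)m/e\ge1/4$. By induction the right side is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DL}]
Pull back by $z\mapsto z^h$ for a suitable $h$, and replace $\zeta$ by an $h$-th root. The restriction of $\HH$ to the punctured disc then extends to a local system on the disc, whose stalk at $0$ contains $\HH_0$. We may thus assume that $\HH$ is a local system on $\Spec K\langle z\rangle$. In our normalization, Lemma \ref{lem:GOS} gives
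\[
\Sw^0\HH_0\le\Sw^0\HH_{[\zeta]}+\epsilon_K\rk\HH .
\]
Let $t\in\Z_{(p)}$ be positive and different from all slopes of the two stalks. After a tame extension, $G_K$ has a character of slope $t$. Twisting by it turns $\Sw^0$ into $\Sw^t+t\rk\HH$ on both sides. Further tame extensions make $\epsilon_K$ tend to $0$. This proves the inequality for a dense set of $t$, and hence for all $t$.
\end{proof}

\section{Stationary phase}

For $b$ in a dense subset $\mathcal B$ of $\mathbb R_{>0}$ we define, after an admissible extension, a monic polynomial $P\in\OO_K[Y]$ and a group $\Gamma$ of order $p$ of automorphisms of the map $P:\mathbb A^1\to\mathbb A^1$.
\begin{itemize}
\item In characteristic $p$, let $b\in p\Z_{(p)}$ and $P=Y^p-\pi^{(p-1)b/p}Y$. The group $\Gamma$ consists of the translations by $\mathbb F_p\pi^{b/p}$.
\item In characteristic $0$, let $b=(m+\frac1{p-1})v(p)-a$, where $m\ge1$, $a\in p^m\Z_{(p)}$ and $0<a<\frac p{p-1}v(p)$. Put $W=1+\pi^{a/p^m}Y$ and $P=\pi^{-a}(W^{p^m}-1)$. The group $\Gamma=\mu_p$ acts on $W$ by multiplication.
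\end{itemize}
Let $\EE_b$ be the complement of the $\Gamma$-invariants in $P_*\Lambda$, and write $\EE_b(g)$ for its pullback by a function $g$. In characteristic $p$ it is a sum of Artin--Schreier sheaves. In characteristic $0$ it is geometrically a sum of Kummer sheaves, extended by zero at the point $-\pi^{-a}$.

Below, discs and polydiscs may be defined over any complete algebraically closed extension of $K$.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item Over the closed unit disc, the cover $P$ is $r$-split for all $r>b$. The stalk of $\EE_b$ at $0$ has slopes at most $b$.
\item On every closed disc of depth at most $b$ inside the closed unit disc, the cohomology of $\EE_b$ vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $v(P(Y)-g)\ge r$. In characteristic $p$, add to $Y$ the unique solution $Y'$ of $P(Y')=g-P(Y)$ with $v(Y')>b/p$. In characteristic $0$, multiply $W$ by the $p^m$-th root of $(1+\pi^ag)/W^{p^m}$ given by the binomial series. This series converges because $a+r>(m+\frac1{p-1})v(p)$. In both cases we get a retraction. The assertion on the stalk follows from Proposition \ref{prop:criterion} with $d=0$.

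(2) The preimage of the disc under $P$ is a disjoint union of discs. The component through a point contains the disc $v(Y-Y_0)\ge b/p$ around that point in characteristic $p$, and the disc $v(W/W_0-1)\ge v(p)/(p-1)$ in characteristic $0$. So $\Gamma$ preserves each component, and it acts trivially on the cohomology of the preimage.
\end{proof}

Let $\DD$ be the open unit polydisc with coordinates $x_1,\dots,x_d$. We shall use the following remark. The pullback of an $r$-split cover by a homomorphism $B\to\OO_K[[x]]$ is trivial on each closed polydisc of depth $r$ in $\DD$. Indeed, a solution of the equations at the center stays in the tube over the whole polydisc, and the retraction turns it into a section.

\begin{proposition}\label{prop:phase}
Let $d\ge2$ be even. Let $f\in\OO_K[[x]]$ have no linear term, and assume that its Hessian at $0$ is invertible over $\OO_K$. Let $\gamma\ge0$ and $r>0$ satisfy $\gamma+r<b$, with $\pi^\gamma\in K$. Let $\NN$ be a local system on $\DD$ that is constant on every closed polydisc of depth $r$, and put $\MM=\NN\otimes\EE_b(\pi^\gamma f)$. If $\BB$ is the closed polydisc around $0$ of small rational depth $\delta>0$, then the maps
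\[
H^d_c(\DD,\MM)\to H^d(\DD,\MM)\to H^d(\BB,\MM)
\]
are isomorphisms, and these spaces have dimension $\rk\MM$.
\end{proposition}
\begin{proof}
We work with Berkovich spaces \cite{Be1}. Put $\delta_0=\min(r,b-\gamma-r)$ and take $\delta<\delta_0$. Write $v(x)=\min_\nu v(x_\nu)$.

The gradient of $f$ at $x$ has valuation $v(x)$. Suppose that $v(x)<\delta_0$. On the polydisc of depth $r$ around $x$, the linear term of $f$ dominates the higher terms. In suitable coordinates, $\pi^\gamma f$ is therefore the projection of this polydisc onto a disc of depth $\gamma+v(x)+r\le b$. By Lemma \ref{lem:E}(2), $\MM$ has no cohomology on the polydisc.

Let $E$ be the closed polydisc of depth $r$ around $0$. Let $\mathrm{pr},\mathrm{add}:\DD\times E\to\DD$ be the projection and the sum, and put $\MM'=R\mathrm{pr}_*\mathrm{add}^*\MM$. The map $\mathrm{add}$ has compact acyclic fibers. So $\MM$ and $\MM'$ have the same cohomology, with or without compact support, on $\DD$, on $\BB$, and on $\DD'=\{v(x)>\delta\}$. We have just shown that $\MM'$ is supported in the compact set $\{v(x)\ge\delta_0\}$. This proves the first assertion, and also shows that $H^*_c(\DD',\MM)=H^*_c(\DD,\MM)$.

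To compute the dimension, let $\lambda$ vary in the closed unit disc. Replace $\NN$ by its pullback under $x\mapsto\lambda x$, and $f$ by $f(0)+\lambda^{-2}(f(\lambda x)-f(0))$. The hypotheses hold for every $\lambda$. On the adic $\lambda$-disc, consider the $d$-th direct images with compact support of the three families $\DD'\subset\BB\subset\DD$. The first and the third are overconvergent \cite[8.3.6]{Hub}, and the map between them is an isomorphism. This map factors through the second, which is constructible \cite[6.2.2]{Hub}. Hence the third is constructible and overconvergent, so it is locally constant \cite[2.7.11]{Hub}. We may therefore take $\lambda=0$.

Now $\NN$ is constant, and in suitable coordinates $f=f(0)+\sum_{\nu\le d/2}x'_\nu x''_\nu$. Project $\BB$ to the coordinates $x'$. By Lemma \ref{lem:E}(2), the direct image of $\MM$ vanishes where $\gamma+v(x')+\delta\le b$. Over the remaining open polydisc, $\MM$ is constant by Lemma \ref{lem:E}(1). Thus $R\Gamma(\BB,\MM)$ is the cohomology with compact support of an open polydisc of dimension $d/2$, with constant coefficients of rank $\rk\MM$.
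\end{proof}

\section{Main results}

The proof of Theorem \ref{thm:toric} has two parts. We first obtain an inequality with an error term. We then make the error negligible by passing to Kummer covers.

Let $(X,U)$ be a pair of even relative dimension $d\ge2$, with a finite unramified map to a projective space. Let $L$ be the pullback of $\OO(2)$. Let $s_0,s_\infty$ be generic quadrics, with zero loci $Q_0,Q_\infty$ in $X$. Put
\[
U'=U-Q_0-Q_\infty,\qquad \mu_i=\deg c_d\big(J^1(L|_{D_i})\big),\qquad \eta=\Big|\chi(U')-\sum_i\mu_i\Big|,
\]
where $J^1$ denotes the bundle of $1$-jets.

\begin{proposition}\label{prop:error}
Let $\GG$ be a local system of rank $n$ on $U$ that is tame on the generic fiber and $r_0$-stable on a covering by charts. Then for all $t\ge0$
\[
\Sw^tR\Gamma_c(U',\GG)\le\sum_i\mu_i\Sw^t\GG_i+n(r_0+1)\eta .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the pencil.} Put $\phi=s_0/s_\infty:U'\to\mathbb G_m$. The quadrics realize all $2$-jets at each point of $D_i$. Quadratic forms with invertible Hessian exist because $d$ is even. A dimension count then shows that the reduction of $\phi$ has exactly $\mu_i$ critical points on $D_i-Q_0-Q_\infty$, that they are nondegenerate, and that they lie over the generic point of $D_i$ for the field $K_0$ of definition of $(X,U,\GG)$. The tube $\DD$ of such a point is therefore an open polydisc in $U'$. Moreover, $\GG|_\DD$ is the pullback of $\GG_i$ by a homomorphism $\OO_{M_i}\to\OO_K[[x]]$, where $M_i$ is formed over $K_0$.

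Put $\KK=R\phi_!\GG[d]$. Up to a geometrically constant complex coming from $Q_0\cap Q_\infty$, this is the restriction to a generic line of the Radon transform of a perverse sheaf. Hence its perverse cohomology sheaves in nonzero degrees are geometrically constant \cite{Br}. Also, its cohomology sheaves extend to local systems near $0$ and $\infty$. Choose an integer $\kappa>0$ such that, on the region $v(\phi)\le-\kappa$, these sheaves are pullbacks of representations of $G_K$.

\emph{Step 2: the twists.} Fix $0<\epsilon<1$. Choose
\[
t=b_0<b_1<\dots<b_J,\qquad b_j-b_{j-1}\le\epsilon,\qquad r_0<b_J\le t+r_0+1,
\]
with $b_j\in\mathcal B$ for $j\ge1$. Choose $c_1,\dots,c_J\in\OO_K^\times$ with distinct reductions. Extend $K$ by elements $\zeta_1,\dots,\zeta_J$ of the residue field that are algebraically independent over the previous residue field. On $Y=\mathbb G_m-\{c_1,\dots,c_J\}$, with coordinate $y$, define
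\[
\LL_0=\Lambda,\qquad \LL_j=\LL_{j-1}\otimes\EE_{b_j}\Big([\zeta_j]\frac y{y-c_j}\Big).
\]
Let $l_j$ be the generic rank of $\LL_j$. The singularities of $\LL_j$ on $\PP^1$ lie in the residue discs of $c_1,\dots,c_j$.

Let $N$ be a large power of $\ell$, and adjoin $\pi^{1/N}$ to $K_0$ and to $K$. Let $U_N$ be the part above $Y$ of the cover $y^N=\pi^\kappa\phi$ of $U'$. Let $\KK_N$ be the pullback of $\KK$ to $Y$. Put
\[
H_j=H^d_c(U_N,\GG\otimes\LL_j)=H^0_c(Y,\KK_N\otimes\LL_j).
\]
In what follows $O(1)$ denotes a quantity bounded independently of $N$. A representation is called \emph{bounded} if its dimension and its slopes are $O(1)$.

On the region $v(y)\le0$, the cohomology sheaves of $\KK_N$ are pullbacks of representations of $G_K$ that do not depend on $N$. It follows that $H^m_c(Y,\KK_N\otimes\LL_j)$ is bounded for $m\neq0$. Indeed, the constant perverse cohomology sheaves contribute groups independent of $N$. The one in degree zero contributes no $H^{-1}_c$, and its $H^1_c$ is, up to a Tate twist, a quotient of a stalk at a fixed rational point with $v(y)=0$.

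The fibers above the $c_j$ are also bounded. So \eqref{eq:cover} gives
\begin{equation}\label{eq:start}
\Sw^tH_0=N\Sw^tR\Gamma_c(U',\GG)+O(1).
\end{equation}
Since $\GG$ is tame, $\chi_c(U',\GG)=n\chi(U')$ by \cite{Il}. The singularities of $\KK_N$ and of $\LL_j$ are disjoint. So the Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{eq:dim}
\dim H_j=l_jNn\chi(U')+O(1).
\end{equation}

\emph{Step 3: semi-continuity.} We claim that, for $1\le j\le J$,
\begin{equation}\label{eq:semi}
\Sw^{b_j}(H_{j-1})/l_{j-1}\le\Sw^{b_j}(H_j)/l_j .
\end{equation}
Replace $[\zeta_j]$ by a variable $z$ in the definition of $H_j$. This gives a constructible sheaf $\HH$ on the $z$-line, defined over a field whose residue field does not involve $\zeta_j$. We check the hypotheses of Theorem \ref{thm:DL}.

The sheaf $\HH$ is the $d$-th direct image with compact support of a local system on a smooth affine variety of dimension $d+1$. By Artin's vanishing theorem it has no punctual sections.

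In characteristic $0$, tameness is automatic. The only singular point that moves with $z$ is $y=c_j/(1+\pi^az)$. For $0<|z|\le1$ it meets none of the others, so $\HH$ is locally constant there.

In characteristic $p$, the sheaf $\HH$ is a cohomology sheaf of a sum of Fourier transforms, in the coordinate $y/(y-c_j)$, of a complex unramified at infinity. Such a transform is locally constant on $\mathbb G_m$. Its vanishing cycles at $0$ are those of the transform of a constant complex, so its monodromy there is unipotent \cite[\S2.3]{La2}, and in particular tame.

The stalk $\HH_0$ is the tensor product of $H_{j-1}$ with the stalk of $\EE_{b_j}$ at $0$. Thus \eqref{eq:semi} follows from Theorem \ref{thm:DL}, Lemma \ref{lem:E}(1) and \eqref{eq:tensor}.

\emph{Step 4: counting small slopes.} Let $l_j\nu_j$ be the number of slopes of $H_j$ greater than $b_j$. Let $n_i(s)$ be the number of slopes of $\GG_i$ greater than $s$, and put $b_{-1}=-1$. We claim that
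\begin{equation}\label{eq:count}
\nu_j\le N\Big(n\eta+\sum_i\mu_i\,n_i(b_{j-1})\Big)+O(1).
\end{equation}
For $j=0$ this follows from \eqref{eq:dim}. Let $j\ge1$, and fix a rational $r$ with $b_{j-1}<r<b_j$. Take $N$ so large that $b_{j-1}+1/N<r$ and $r+\kappa/N<b_j$.

Above the tubes of the critical points on $D_i$ there are $N\mu_i$ disjoint open polydiscs $\DD\subset U_N$. Center each at the critical point of $\phi$, which is rational by Hensel's lemma. There $[\zeta_j]y/(y-c_j)=\pi^{\kappa/N}f$, where $f$ is a function of $\phi$ with unit derivative. So $f$ is as in Proposition \ref{prop:phase}.

Let $\GG^-$ be the direct summand of $\GG|_\DD$ given by the part of $\GG_i$ with slopes at most $b_{j-1}$. By \eqref{eq:nonlog}, the splitting field of that part is $r$-split. By Lemma \ref{lem:E}(1), so are the covers defining $\LL_{j-1}$. Hence $\NN=\GG^-\otimes\LL_{j-1}$ is constant on polydiscs of depth $r$, and Proposition \ref{prop:phase} applies to $\MM=\GG^-\otimes\LL_j$. The composite
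\[
\bigoplus_\DD H^d_c(\DD,\MM)\longrightarrow H_j\longrightarrow\bigoplus_\DD H^d(\BB,\MM)
\]
is therefore an isomorphism of representations of dimension $l_jN\sum_i\mu_i(n-n_i(b_{j-1}))$.

Let $r'>b_j$ be rational. Then $\BB$ is an $r'$-domain in a chart $A$. On $\BB$, every element of $\OO_K[[x]]$ is congruent modulo $\pi^{r'}$ to an element of $A$. So $\MM$ is $r'$-stable by Lemma \ref{lem:stable}(1). By Proposition \ref{prop:criterion}, the slopes of $H^d(\BB,\MM)$ are at most $b_j$. Comparing with \eqref{eq:dim} gives \eqref{eq:count}.

\emph{Step 5: the last twist.} We claim that
\begin{equation}\label{eq:end}
\Sw^{b_J}H_J=O(1).
\end{equation}
Cut the analytic space of $U_N$ into the closed part $v(y)\le0$ and the open part $v(y)>0$.

The cohomology with compact support of the closed part is built from fixed representations tensored with $H^*_c(\{v(y)\le0\},\LL_J)$. The latter does not depend on $N$. It is finite, because $H^*_c(Y,\LL_J)$ is finite and so is the cohomology with compact support of the punctured residue disc of $0$, by constructibility of nearby cycles. So this contribution is bounded.

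The open part is exhausted by the compact sets where $v(y)\ge\delta$ and the local equations of all boundary divisors of $U'$ have valuation at most $1/\delta$. Its cohomology with compact support is the limit of the cohomology of these sets, relative to the subsets where one of the inequalities is an equality. By the Mayer--Vietoris sequence, we need only bound the slopes for affinoids that lie above a chart of $(X,U')$ and are defined by monomial inequalities.

Adjoining $N$-th roots of $\pi_0$, of the $T_\nu$ and of a unit, we obtain a finite \'etale Galois cover $\Omega$ of such an affinoid. It is an $r'$-domain, for every $r'$, in a chart in which $y$ is a monomial. For congruent points of $\Omega$ we have $x(y)\equiv x'(y)$. The same then holds for the functions $y/(y-c_j)$. Hence $\GG\otimes\LL_J$ is $r'$-stable on $\Omega$ for all $r'>b_J$, by Lemma \ref{lem:stable}(1) and because $b_J>r_0$. Proposition \ref{prop:criterion} and the Hochschild--Serre spectral sequence show that the open part has slopes at most $b_J$. This proves \eqref{eq:end}.

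\emph{Step 6: conclusion.} By the definition of $\nu_j$ and by \eqref{eq:semi},
\[
\Sw^{b_j}(H_j)/l_j\le(b_{j+1}-b_j)\nu_j+\Sw^{b_{j+1}}(H_{j+1})/l_{j+1}\qquad(0\le j<J).
\]
Sum over $j$, use \eqref{eq:start}, \eqref{eq:count} and \eqref{eq:end}, divide by $N$, and let $N\to\infty$. We get
\[
\Sw^tR\Gamma_c(U',\GG)\le n\eta(b_J-t)+\sum_i\mu_i\sum_{j=0}^{J-1}(b_{j+1}-b_j)\,n_i(b_{j-1}).
\]
A slope $\lambda$ of $\GG_i$ contributes at most $\max(\lambda-t,0)+2\epsilon$ to the inner sum. Letting $\epsilon\to0$ finishes the proof.
\end{proof}

We also need a positivity statement. The argument is the usual one for generic vanishing on tori; compare \cite{GL}.

\begin{lemma}\label{lem:pos}
Let $V$ be an affine $K$-variety of pure dimension $m$, which is the complement of a simple normal crossings divisor in a smooth projective variety. Assume that some unit $u$ on $V$ has nonzero order along every boundary component. Then $(-1)^m\Sw^tR\Gamma_c(V,\GG)\ge0$ for every tame smooth $\overline{\mathbb Q}_\ell$-sheaf $\GG$ on $V$.
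\end{lemma}
\begin{proof}
Twist $\GG$ by a Kummer sheaf of $u$ of large $\ell$-power order. This does not change $\Sw^tR\Gamma_c$, because the twist is trivial modulo $\ell$. The local monodromy along each boundary component now has no eigenvalue $1$, so $R\Gamma_c=R\Gamma$. Since $V$ is affine, this complex is concentrated in degree $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
We prove the theorem for all toric pairs in the sense of Section 2.3. The lower bound is Lemma \ref{lem:pos}, with $u$ a general character of the torus.

The upper bound is trivial for $d=0$. If $d$ is odd, take the product with the toric pair $(\PP^1,\PP^1_K-\{0,1,\infty\})$. This changes neither side, by the K\"unneth formula and Lemma \ref{lem:ext}(2). So we may assume that $d\ge2$ is even. Choose $r_0$ as in Lemma \ref{lem:stable}(2) for a reduction of $\GG$ modulo $\ell$.

Let $q$ be a power of $\ell$, and adjoin $\pi_0^{1/q}$ to $K$. Let $U_q\to U$ be the pullback of the $q$-th power map of the torus, and let $e_q$ be its degree. Let $\rho:X_q\to X$ be the normalization of $X$ in $U_q$.

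Near each point of $X$, every boundary coordinate is a unit times exactly one toric coordinate, and the other toric coordinates are units. So, \'etale locally, $X_q$ is obtained by replacing $\pi_0$ and the boundary coordinates by their $q$-th roots. This has the following consequences.
\begin{itemize}
\item $(X_q,U_q)$ is a pair, and the reduction of $\GG$ is $r_0$-stable on it, with the same $r_0$.
\item The map $\rho$ is \'etale at the generic points of the special fiber, so the slopes of $\GG$ there are unchanged.
\item The logarithmic cotangent bundle of $X_q$ is the pullback of that of $X$. The boundary divisors of $X_q$ are $1/q$ times the pullbacks of those of $X$.
\item The lifted map $X_q\to\TT$ is finite and unramified. Fix a projective embedding of $\TT$. The resulting line bundle $L$ on $X_q$ is such that $L^q$ is the pullback of a fixed line bundle on $X$.
\end{itemize}

We apply Proposition \ref{prop:error} to $(X_q,U_q)$. The number $\chi(U_q')$ is the degree of the top Chern class of the cotangent bundle of the generic fiber with logarithmic poles along the boundary, $Q_0$ and $Q_\infty$. Expand this class and the classes $c_d(J^1L)$ by the residue and jet exact sequences. Every term that involves $L$ or a boundary divisor is $O(e_q/q)$. Therefore
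\[
\chi(U'_q)=e_q\big(\chi(U)+O(1/q)\big),\qquad
\sum_{D_{i'}\text{ above }D_i}\mu_{i'}=e_q\big(\chi(D_i^\circ)+O(1/q)\big).
\]
Specializing the top Chern class of the logarithmic cotangent bundle gives $\chi(U)=\sum_i\chi(D_i^\circ)$. Hence $\eta=O(e_q/q)$.

Finally, in the Grothendieck group,
\[
R\Gamma_c(U'_q)=R\Gamma_c(U_q)-R\Gamma_c(U_q\cap Q_0)-R\Gamma_c(U_q\cap Q_\infty)+R\Gamma_c(U_q\cap Q_0\cap Q_\infty).
\]
By Lemma \ref{lem:pos}, each of the last three terms, taken with its sign, has nonnegative $\Sw^t$. Together with \eqref{eq:cover} and Proposition \ref{prop:error}, this gives
\[
e_q\Sw^tR\Gamma_c(U,\GG)\le\Sw^tR\Gamma_c(U'_q,\GG)\le e_q\Big(\sum_i\chi(D_i^\circ)\Sw^t\GG_i+O(1/q)\Big).
\]
Divide by $e_q$ and let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
A proper relative curve over $\OO_K$ is projective. Apply Lemma \ref{lem:toric}, taking the coefficients of the hyperplanes to be independent variables with the Gauss valuation. Let $K'$ be a finite unramified extension of the resulting complete field over which all the added points $x$ are rational.

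If $x$ specializes to $D_i$, it defines an embedding $M_i\to K'$ of ramification index one. The residue extension is separable, because the variety of incident points and hyperplanes is smooth over $D_i$ and generically \'etale over the space of hyperplanes. By Lemma \ref{lem:ext}(2), $\GG_x$ and $\GG_i$ have the same slopes.

Given $\epsilon>0$, extend $K'$ as in Lemma \ref{lem:ext}(3). The result is an admissible extension of $K$, over which
\[
\Sw^t\GG_x\ge\Sw^t\GG_i-\epsilon\rk\GG .
\]
Let $m_i$ be the number of added points on $D_i$; it does not depend on $\epsilon$. Theorem \ref{thm:toric} for the enlarged pair gives
\[
-\Sw^tR\Gamma_c(U,\GG)+\sum_x\Sw^t\GG_x\le\sum_i\big(m_i-\chi(D_i^\circ)\big)\Sw^t\GG_i .
\]
Combine the two inequalities and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We use induction on $d$, the case $d=0$ being clear. Put $S=\max_i\Sw^t\GG_i$. All the auxiliary pairs below are chosen independently of $\ell$, $\GG$ and $t$.

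Let $U^-\subset U$ be the open subset given by Lemma \ref{lem:toric}. By Theorem \ref{thm:toric}, $|\Sw^tR\Gamma_c(U^-,\GG)|$ is at most a constant times $S$. The difference between $R\Gamma_c(U,\GG)$ and $R\Gamma_c(U^-,\GG)$ is an alternating sum over the intersections of $U$ with the added hyperplanes. These are pairs of smaller dimension, and the slopes of $\GG$ on them are bounded by those of the $\GG_i$ (Section 2.3). By induction, $|\Sw^tR\Gamma_c(U,\GG)|$ is at most a constant times $S$.

Let $H$ be a generic hyperplane. The extension by zero of $\GG[d]$ to $X_K$ is perverse. So the weak Lefschetz theorem gives an injection
\[
H^j_c(U,\GG)\to H^j_c(U\cap H,\GG)\quad\text{for }j<d,
\]
and a surjection
\[
H^{j-2}_c(U\cap H,\GG)(-1)\to H^j_c(U,\GG)\quad\text{for }j>d.
\]
By induction the theorem holds for $j\neq d$. The bound on the alternating sum then gives it for $j=d$.
\end{proof}

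\end{document}
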